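\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bsni{\bigskip\noindent}
\newcommand\bbc{\mathbb{C}}
\newcommand\bbd{\mathbb{D}}
\newcommand\bbp{\mathbb{P}}
\newcommand\bbr{\mathbb{R}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\K{\mathrm{K}}
\newcommand\an{^{\mathrm{an}}}
\newcommand\na{^{\mathrm{NA}}}
\newcommand\MA{\,\mathrm{MA}}
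\newcommand\FS{\mathrm{FS}}
\newcommand\eps{\varepsilon}
\newcommand\Mmin{M_{\min}}
\DeclareMathOperator{\ord}{ord}

\title{The K-energy over a degeneration of complex manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $(X,L)$ be a meromorphic degeneration of polarized manifolds over the punctured disc. Reboulet identified the non-Archimedean finite-energy metrics on $L$ with the hybrid maximal metrics, and computed the slopes of Deligne pairings along them. We extend this correspondence to the Mabuchi K-energy. Its slope along a relatively maximal metric is the non-Archimedean K-energy if the metric is hybrid maximal, and is infinite otherwise. It follows that the non-Archimedean K-energy over $\bbc((z))$ is convex. If uncountably many fibres carry cscK metrics, we prove that it attains its minimum, and that this minimum is the slope of the fibrewise minimum of the K-energy. The proof rests on a coercivity estimate with logarithmic loss, which also shows that cscK metrics then exist on all fibres outside a discrete set.
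\end{abstract}

\tableofcontents

\section*{Introduction.}

\paragraph{Overview.}
The variational approach to constant scalar curvature K\"ahler (cscK) metrics compares the growth of the K-energy along geodesic rays with a non-Archimedean functional. A ray is an $S^1$-invariant metric on a product family over the punctured disc $\bbd^*$. In \cite{reb}, Reboulet removed both the invariance and the product structure. To a meromorphic degeneration $(X,L)\to\bbd^*$ he attaches the space $\hat\cE^1(L)$ of relatively maximal metrics with fibrewise finite energy and logarithmic growth. His Theorem B identifies the space $\cE^1(L_\K\an)$ of finite-energy metrics over $\K=\bbc((z))$ with the subspace of \emph{hybrid maximal} metrics. It also shows that, on this subspace, the slope of any Deligne pairing is the corresponding non-Archimedean pairing.

\bsni The K-energy $M$ is out of reach of that theorem, because its entropy part is only lower semicontinuous. We first extend the theorem to $M$. We then show that the correspondence is compatible with minimizing $M$.

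\paragraph{The slope of the K-energy.}
Put $\ell(z)=\log|z|^{-2}$. We write metrics as potentials $u$ relative to a reference metric on a model of $(X,L)$, which also normalizes $M$ on each fibre $X_z$. Let $h$ be the harmonic function on the disc whose boundary values are the K-energies of the boundary data. Precise definitions are in Section \ref{sec1}.

\bsni\textbf{Theorem A (\ref{thm_slope}, \ref{thm_convex}).} Let $u\in\hat\cE^1(L)$, with non-Archimedean limit $\varphi$.
\begin{itemize}
\item If $u$ is hybrid maximal, then $M(u_z)\le M\na(\varphi)\,\ell(z)+h(z)$ for all $z\in\bbd^*$, and
$$\lim_{z\to0}\frac{M(u_z)}{\ell(z)}=M\na(\varphi)\in\bbr\cup\{+\infty\}.$$
\item If $u$ is not hybrid maximal, then $\ell(r)^{-1}\fint_{|z|=r}M(u_z)\to+\infty$ as $r\to0$.
\item The functional $M\na$ is convex along the psh geodesics of $\cE^1(L_\K\an)$.
\end{itemize}

\noindent For rays, the first two statements are known. Li \cite{li} proved the second one and the lower bound in the first. The equality is due to Boucksom--Jonsson \cite[Theorem C]{bj}; see also Darvas--Zhang \cite{dz}. Asymptotics of $M$ along Fubini--Study metrics attached to test configurations and arcs are in \cite{bhj}, \cite{dr}. Convexity of $M\na$ is discussed in \cite[Example 4.7.5]{reb} in the trivially valued case, conditionally on the entropy approximation conjecture. That conjecture has since been proved by Trusiani, and over Laurent series by Boucksom \cite{tru}. We do not use it.

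\paragraph{Minimizing the K-energy.}
Set $\Mmin(z)=\inf M$, the infimum being taken over the potentials on $X_z$. If $X_z$ has a cscK metric, this is its K-energy. Theorem A shows that the slope of $\Mmin$ is at most $\inf M\na$. It is natural to ask for equality, and for a minimizer of $M\na$, that is, a non-Archimedean cscK metric. We make the following assumption:
\begin{equation}\tag{$\star$}\label{star}
\text{for uncountably many $z\in\bbd^*$, the class $c_1(L_z)$ contains a cscK metric.}
\end{equation}
Automorphisms are allowed. By \cite{fs}, \eqref{star} holds as soon as one fibre has a cscK metric and finitely many polarized automorphisms.

\bsni\textbf{Theorem B (\ref{thm_min}).} Under \eqref{star}, $M\na$ attains its minimum on $\cE^1(L_\K\an)$, and
$$\min M\na=\lim_{r\to0}\frac1{\ell(r)}\fint_{|z|=r}\Mmin=\lim_{r\to0}\frac1{\ell(r)}\sup_{|z|=r}\Mmin.$$

\bsni On model metrics, $M\na$ is a logarithmic CM degree, so this is a form of the CM minimization problem of Odaka \cite{oda18}. See Frey \cite{frey1}, \cite{frey2} for recent results on that problem.

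\paragraph{Uniform coercivity.}
Theorem B requires control of the cscK potentials as $z\to0$. Let $J_\Gamma$ be the $J$-functional, reduced modulo the automorphisms of the fibre.

\bsni\textbf{Theorem C (\ref{thm_coercive}).} Assume \eqref{star}, and let $r<1$. There are $\delta>0$ and a nonzero polynomial $q$ such that
$$M(u)\ge\delta J_\Gamma(u)+\log|q(z)|^2$$
for all $0<|z|\le r$ and all finite-energy potentials $u$ on $X_z$. All but finitely many of these fibres carry cscK metrics.

\bsni Thus, in a smooth polarized family over an irreducible algebraic curve, the set of cscK fibres is either countable or cofinite (Corollary \ref{cor_zariski}). When the automorphism groups are finite, this is the Zariski openness of the cscK condition over a curve. Openness was known for K\"ahler--Einstein Fano manifolds (\cite{don}, \cite{oda13}), and under a priori geometric bounds (\cite{don}, \cite{zz}). In general, Dervan \cite{der} showed that the condition is very general.

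\paragraph{The method.}
We write $M$ as a supremum of functionals $M_{k,m}$, each built from a single space of adjoint sections. Up to a multiple of the Monge--Amp\`ere energy, $M_{k,m}$ is increasing and varies plurisubharmonically in every family. These functionals are relatives of the Bergman kernel approximation of Berman--Berndtsson \cite{bb} and of the quantized K-energy of Darvas--Zhang. The use of an Aubin--Yau equation to approximate the entropy, and the idea that coercivity is seen at a finite level, come from \cite{dz}; see also \cite{dz2}. The $L^{2/m}$ extension argument is that of Berndtsson--P\u aun \cite{bp}. Infinite slopes are detected as in \cite{li}, and our minimizer is built like the destabilizing ray of \cite{bbj}.

\bsni We do not prove that $\Mmin/\ell$ converges pointwise. We also leave open the case where the K-energy of the fibres is bounded below but \eqref{star} fails, and we only treat one-dimensional bases.

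\paragraph{Organization of the paper.}
Section \ref{sec1} contains reminders. Section \ref{sec2} introduces the functionals $M_{k,m}$. Theorems A, C and B are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5} respectively. Numbered references to \cite{reb} are to its 2021 arXiv version.

\section{Finite-energy metrics over a degeneration.}\label{sec1}

\subsection{The setting.}

Let $\pi:\cX\to\{|z|<\rho\}$, $\rho>1$, be a projective morphism from a complex manifold. We assume that $\cX_0$ has simple normal crossing (snc) support, and that the other fibres $X_z$ are smooth and connected, of dimension $n\ge1$. Let $\cL$ be a relatively very ample line bundle, and let $(X,L)$ be the restriction of $(\cX,\cL)$ to $\bbd^*$. Every degeneration in the sense of \cite{reb} has such a model after $L$ is replaced by a multiple, which only rescales our functionals.

\bsni We normalize $dd^c$ by $dd^c\log|z|^2=\delta_0$. Fix a smooth metric $\phi_0$ on $\cL$ with K\"ahler curvature form $\omega$. Its restriction over the unit circle is our boundary data; all smooth, fibrewise strictly psh boundary data arise in this way. Psh metrics are written $\phi_0+u$, with $u$ an $\omega$-psh function.

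\bsni Fix also a smooth metric $\kappa$, with curvature $\theta$, on
$$K^{\log}_\cX=K_{\cX/\bbd}+\cX_{0,\mathrm{red}}-\cX_0.$$
It defines a volume form $\nu=e^\kappa$ on each $X_z$. Put $\lambda=1+\ell$. A computation in snc coordinates gives, on $X_z$,
\begin{equation}\label{eq_nu}
C^{-1}\omega^n\le\nu\le e^{C\lambda}\omega^n,\qquad \nu(X_z)\le C\lambda^n.
\end{equation}
Unless we work on a fixed fibre, constants $C$ do not depend on $z$. We set $V=(L_z^n)$ and $\bar S=-n(K_{X_z}\cdot L_z^{n-1})/V$.

\subsection{Reminders on energy functionals.}

Let $(\cE^1_z,d_1)$ be the space of finite-energy potentials on $X_z$ \cite{dar}. We write $\omega_u=\omega+dd^cu$, $\MA(u)=V^{-1}\omega_u^n$, $\|u\|=d_1(u,0)$, and
$$I(u,v)=\int(u-v)(\MA(v)-\MA(u)),\qquad I(u)=I(u,0).$$
For a smooth closed $(1,1)$-form $\eta$ on $\cX$, let $\gamma_\eta$ solve $dd^c\gamma_\eta=V^{-1}\pi_*(\eta\wedge\omega^n)$ on $\bbd$, with zero boundary values. The right-hand side has an $L^{1+\eps}$ density, so $\gamma_\eta$ is continuous on $\overline\bbd$. For $u\in\cE^1_z$, set
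$$E_\eta(u)=\gamma_\eta(z)+\frac1V\sum_{j=0}^{n-1}\int_{X_z}u\,\eta\wedge\omega_u^j\wedge\omega^{n-1-j},\qquad
\langle w;u\rangle_\eta=\int_{X_z}w\MA(u)+E_\eta(u).$$
The second expression is a normalized Deligne pairing. The Monge--Amp\`ere energy is $E(u)=\langle u;u\rangle_\omega/(n+1)$, with $E=-\infty$ outside $\cE^1_z$. We have $E(v)-E(u)\le\int(v-u)\MA(u)$, and $d_1(u,v)=E(v)-E(u)$ if $u\le v$.

\bsni Suppose that $\eta$ is the K\"ahler curvature form of a line bundle and that $w$ is $\eta$-psh. Then $\langle w;u\rangle_\eta\in[-\infty,\infty)$ is nondecreasing in $w$ and $u$, and continuous along decreasing sequences. The curvature formula for Deligne pairings and regularization give the following.

\begin{lemma}\label{lem_deligne}
Let $B\to\bbd^*$ be a holomorphic map from a connected manifold. Let $u$ be $\omega$-psh and $w$ be $\eta$-psh on $X\times_{\bbd^*}B$. Then $b\mapsto E(u_b)$ is psh or identically $-\infty$. If every $u_b$ has finite energy, the same holds for $b\mapsto\langle w_b;u_b\rangle_\eta$.
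\end{lemma}

\noindent The K-energy is $M=H+R$, where
$$H(u)=\int\log\frac{\MA(u)}{\nu}\MA(u),\qquad R=E_\theta+\bar SE,$$
and $H(u)=+\infty$ if $\MA(u)$ is not absolutely continuous. Both terms are invariant under adding constants. We let $h$ be the harmonic extension to $\bbd$ of $\zeta\mapsto M(0_\zeta)$, $|\zeta|=1$, where $0_\zeta$ is the zero potential on $X_\zeta$. By \eqref{eq_nu}, $M(0_z)\le C$. Jensen's inequality gives
\begin{equation}\label{eq_entropy}
H(u)\ge\int f\MA(u)-\log\int e^f\nu
\end{equation}
whenever the right-hand side makes sense.

\bsni With dimensional constants, $I$ satisfies a quasi-triangle inequality, $I\le Cd_1$, and
\begin{equation}\label{eq_holderI}
\Big|\int(v-v')(\MA(u)-\MA(u'))\Big|\le C\,I(u,u')^\alpha I(v,v')^\alpha\max\{I(u),I(u'),I(v),I(v')\}^{1-2\alpha},
\end{equation}
where $\alpha=2^{-n}$ (\cite{bbegz}, \cite[Appendix A]{bbj}). Comparing $u$ and $u'$ with their rooftop envelope, one deduces a bound for $\int|u-u'|\MA(v)$ by the right-hand side of \eqref{eq_holder} below. Since $\pm\theta\le C\omega$ on $\cX$, we have $|R(u)-R(u')|\le C\int|u-u'|\MA((u+u')/3)$. Hence, uniformly in $z$,
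\begin{equation}\label{eq_holder}
|R(u)-R(u')|+\Big|\int v\,(\MA(u)-\MA(u'))\Big|\le C\,d_1(u,u')^\alpha\max\{\|u\|,\|u'\|,\|v\|\}^{1-\alpha}.
\end{equation}

\bsni Let $\Gamma_z$ be the identity component of $\mathrm{Aut}(X_z,L_z)$ modulo scalars. For $g\in\Gamma_z$, let $g^*u$ be the potential of $g^*(\phi_0+u)$, defined up to a constant. Set
$$J(u)=\|u-\sup u\|=\sup u-E(u)+E(0),\qquad J_\Gamma(u)=\inf_{g\in\Gamma_z}J(g^*u).$$
By \eqref{eq_holder}, $|R|\le C(1+J)$. On a fixed fibre we use the following results.
\begin{itemize}
\item[(K1)] A sequence with $|\sup u_j|\le C$ and $H(u_j)\le C$ has a $d_1$-convergent subsequence, and $H$ is lower semicontinuous. For every $c>0$, $\int e^{-cu}\nu$ is bounded on bounded subsets of $\cE^1_z$ \cite{bbegz}.
\item[(K2)] $M$ is convex along the geodesics of $\cE^1_z$, and its infimum can be computed on smooth K\"ahler potentials \cite{bb}, \cite{bdl17}.
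\item[(K3)] There is a cscK metric in $c_1(L_z)$ if and only if $M$ is $\Gamma_z$-invariant and $M\ge\delta J_\Gamma-C$ for some $\delta>0$ \cite{bdl20}, \cite{cc}. In that case $\Gamma_z$ is reductive (Matsushima--Lichnerowicz).
\end{itemize}

\subsection{The non-Archimedean limit.}

We view metrics on $L_\K\an$ as functions on $X_\K\an$, using the model $\cL$. The objects $\MA$, $E\na_\eta$, $\langle\cdot\,;\cdot\rangle\na_\eta$, $E\na$ and $R\na$ are defined by the formulas above, without the term $\gamma_\eta$. They are continuous along decreasing sequences in $\cE^1(L_\K\an)$; see \cite{bfj15}, \cite{bfj16}.

\bsni Let $\cX'\to\cX$ be an snc model with central fibre $\sum b_ZZ$, and let $x_Z=b_Z^{-1}\ord_Z$. The log discrepancy $A:X_\K\an\to[0,\infty]$ satisfies $A(x_Z)=b_Z^{-1}\ord_Z(K^{\log}_{\cX'}-K^{\log}_\cX)$. It is affine on the faces of dual complexes, and equals $\sup_{\cX'}A\circ r_{\cX'}$, where $r_{\cX'}$ is the retraction onto the dual complex \cite{bjtrop}. In particular it is lower semicontinuous. A psh function $\varphi$ is continuous on dual complexes, and $\varphi\circ r_{\cX'}$ decreases to $\varphi$ \cite{bfj16}. We set
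$$M\na(\varphi)=\int A\MA(\varphi)+R\na(\varphi).$$

\bsni A \emph{smooth model function} is a function $f$ on $X$ which, on some snc model, is locally $-\sum a_Z\log|y_Z|^2$ plus a smooth function. Here $a_Z\in\mathbb{Q}$ and $y_Z$ is a local equation of $Z$. It defines a model function $f\na$, with $f\na(x_Z)=a_Z/b_Z$. Model functions are dense in $C^0(X_\K\an)$, and each comes from a multiple of a difference of $\omega$-psh smooth model functions. We also use the following facts.
\begin{itemize}
\item[(N1)] If $w$ is $\eta$-psh over a punctured neighbourhood of $0$ and $w\le C\ell$, its generic Lelong numbers define an $\eta$-psh function $w\na$, with $w\na(x_Z)=-\ord_Z(w)/b_Z$ \cite[Theorem 3.3.1]{reb}.
\item[(N2)] Every $\eta$-psh function on $X_\K\an$ is a decreasing limit of functions $f_j\na$, with $f_j$ an $\eta$-psh smooth model function \cite{bfj15}, \cite{bfj16}. If $w\na\le f_j\na$, then $w\le f_j+O(1)$ near $\cX_0$ \cite[Proposition 3.6.1]{reb}.
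\item[(N3)] For smooth model functions, $\langle f_z;f'_z\rangle_\eta=\langle f\na;f'^{\,\mathrm{NA}}\rangle\na_\eta\,\ell(z)+O(1)$ \cite[Theorem 4.2.2, Remark 4.2.3]{reb}.
\end{itemize}
Let $u\le C\ell$ be $\omega$-psh with fibrewise finite energy. By monotonicity, (N2) and (N3) give $\limsup E(u_z)/\ell\le E\na(u\na)$. If $u\na$ has finite energy and $w$ is as in (N1), they also give
\begin{equation}\label{eq_limsup}
\limsup_{z\to0}\ \langle w_z;u_z\rangle_\eta/\ell(z)\le\langle w\na;u\na\rangle\na_\eta.
\end{equation}

\bsni Let $\chi$ solve $\Delta_\omega\chi=-(n+1)$ on $\pi^{-1}(\bbd)$ with zero boundary values. Then $0\le\chi\le C\ell$, and $u-\chi$ is subharmonic for every $\omega$-psh $u$. So logarithmic growth together with the boundary condition implies $u\le C\ell$ on $X$. By \cite[Corollary 2.4.4 and Theorem B]{reb}, the spaces studied there can therefore be described as follows.

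\begin{defi}
The space $\hat\cE^1(L)$ consists of the $\omega$-psh functions $u$ on $X$ such that $u\le C\ell$ for some $C$, and $E(u_z)=\hat E(u)\,\ell(z)$ on $\bbd^*$ for some real number $\hat E(u)$. Then $\hat E(u)\le E\na(u\na)$, and $u$ is \emph{hybrid maximal} if equality holds.
\end{defi}

\noindent Every $\varphi\in\cE^1(L_\K\an)$ is the limit $u\na$ of a unique hybrid maximal $u$ \cite[Theorems B and 4.3.3]{reb}.

\section{The K-energy as a supremum of subharmonic functionals.}\label{sec2}

\subsection{Finite-level functionals.}

Fix $k_0$ such that, for $k\ge k_0$, the bundle $K^{\log}_\cX+k\cL$ is relatively very ample and $\eta_k=\theta+k\omega$ is K\"ahler. For $k>k_0$ and $m\ge1$, let $\FS_{k,m}$ be the set of $\eta_k$-psh functions
$$w=\tfrac1m\log|s|^2$$
on $X_z$, where $s$ is a nonzero finite tuple in $H^0(X_z,m(K_{X_z}+kL))$. Let $\tau$ be a frame of the direct image of $m(K^{\log}_\cX+k\cL)$. By Kodaira vanishing it restricts to a basis on each $X_z$. So these functions are the $\frac1m\log|b\tau|^2$, with $b$ a nonzero square matrix. Note that $\FS_{k,m}\subset\FS_{k,mm'}$.

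\bsni With $c_k=(n+1)k-\bar S$, define
\begin{align}
F_k(w,u)&=\int(w-ku)\MA(u)-\log\int e^{w-ku}\nu+R(u)\label{eq_F1}\\
&=\langle w;u\rangle_{\eta_k}-\log\int e^{w-ku}\nu-c_kE(u),\label{eq_F2}
\end{align}
and
$$M_{k,m}(u)=\sup_{w\in\FS_{k,m}}F_k(w,u),\qquad G_{k,m}=M_{k,m}+c_kE.$$

\begin{theorem}\label{thm_sup}
The following hold.
\begin{itemize}
\item[(i)] $M_{k,m}\le M$, and $M_{k,m}$ is bounded below on bounded subsets of $\cE^1_z$. The functional $G_{k,m}$ is nondecreasing, and $G_{k,m}(u+c)=G_{k,m}(u)+c_kc$.
\item[(ii)] In the setting of Lemma \ref{lem_deligne}, if every $u_b$ has finite energy, then $b\mapsto G_{k,m}(u_b)$ is psh.
\item[(iii)] $M=\sup_{k,m}M_{k,m}$ on $\cE^1_z$.
\item[(iv)] If $X_z$ has a cscK metric, there are $k$, $m$, $\delta>0$ and $C$ such that $M_{k,m}\ge\delta J_\Gamma-C$ on the smooth potentials of $X_z$.
\end{itemize}
\end{theorem}

\noindent In (i), the inequality is \eqref{eq_entropy}. The lower bound follows from (K1) on taking a fixed smooth $w$, and the rest is read off \eqref{eq_F2}. Before proving the other statements, we record a consequence.

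\begin{corollary}\label{cor_max}
Let $u$ be $\omega$-psh over an open set $U\subset\bbd^*$, with $E(u_z)$ harmonic. Then $M_{k,m}(u_z)$ is subharmonic on $U$. Let $\zeta\in\partial U\setminus\{0\}$, and let $v_z$ be a smooth family of K\"ahler potentials near $\zeta$. If $u_z\le v_z+o(1)$ and $E(u_z)\to E(v_\zeta)$ as $z\to\zeta$, then $\limsup_{z\to\zeta}M_{k,m}(u_z)\le M(v_\zeta)$.
\end{corollary}
\begin{proof}
The first claim follows from (ii). By (i), $G_{k,m}(u_z)\le M(v_z)+c_kE(v_z)+o(1)$, which gives the second.
\end{proof}

\noindent Let $u\in\hat\cE^1(L)$. Any finite maximum of the functions $M_{k,m}(u_z)-h(z)$ is subharmonic, with nonpositive upper limit on the unit circle. So its mean over $|z|=r$, divided by $\ell(r)$, increases as $r$ decreases. By (iii) and monotone convergence, the slope
$$\hat M(u)=\lim_{r\to0}\frac1{\ell(r)}\fint_{|z|=r}M(u_z)$$
exists in $\bbr\cup\{+\infty\}$.

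\subsection{Plurisubharmonic variation.}

Let $\cY$ be a complex manifold, projective over a disc $D$, and assume that the projection is a submersion above the centre $t_0$. Let $\phi$ be a psh metric on a line bundle $N$ over $\cY$. For a tuple $S$ of sections of $m(K_{\cY/D}+N)$, put $\|S\|_t=\int_{Y_t}|S|^{2/m}e^{-\phi}$. We denote by $\fint_D$ the mean with respect to area.

\begin{lemma}\label{lem_ext}
Let $s$ be such a tuple on $Y_{t_0}$, with $\|s\|_{t_0}=1$. If $s$ has an extension $S$ with $\fint_D\|S\|_t<\infty$, then for every $\eps>0$ it has one with $\fint_D\|S\|_t\le1+\eps$.
\end{lemma}
\begin{proof}
For $m=1$, the optimal Ohsawa--Takegoshi theorem \cite{gz} extends each section with $\fint_D\|S\|_t\le\|s\|_{t_0}$. Apply it to each component of $s$, with the psh metric $\phi+(1-\frac1m)\log|S|^2$ on $N+(m-1)(K_{\cY/D}+N)$. We get an extension $S'$ with
$$\fint_D\int_{Y_t}|S'|^2|S|^{2/m-2}e^{-\phi}\le1.$$
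H\"older's inequality gives $\fint_D\|S'\|_t\le(\fint_D\|S\|_t)^{1-1/m}$. It remains to iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sup}(ii).]
Write $w=\frac1m\log|b'\tau|^2$. By Lemma \ref{lem_deligne}, $\langle w;u_b\rangle_{\eta_k}$ is upper semicontinuous in $(b,b')$. By Fatou's lemma, $\int e^{w-ku_b}\nu$ is lower semicontinuous. The supremum over the compact set $\|b'\|=1$ is therefore upper semicontinuous, and it is finite.

\bsni Let $D$ be a small holomorphic disc in $B$ with centre $t_0$. Let $w=\frac1m\log|s|^2$ satisfy $\int e^{w-ku_{t_0}}\nu=1$. Finite-energy potentials have zero Lelong numbers, so $u$ has none on the total space, and $e^{-ku}$ is locally integrable by Skoda's theorem. Thus Lemma \ref{lem_ext} applies with $\phi=k(\phi_0+u)$. It gives an extension $W=\frac1m\log|S|^2$ of $w$ with $\fint_D\int e^{W-ku}\nu\le1+\eps$. By Lemma \ref{lem_deligne} and Jensen's inequality,
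$$\langle w;u_{t_0}\rangle_{\eta_k}\le\fint_D\langle W_t;u_t\rangle_{\eta_k}\le\fint_DG_{k,m}(u_t)+\log(1+\eps).$$
Taking the supremum over $w$ yields the submean inequality.
\end{proof}

\subsection{Approximation and coercivity on a fixed fibre.}

Fix $z$, and put $\beta=k-k_0$. For $u\in\cE^1_z$, the equation
$$\MA(v)=e^{\beta v-ku}\nu$$
has a unique continuous $\omega$-psh solution, since $e^{-ku}\in L^2$ \cite{egz}. The function $\beta v$ is $\eta_k$-psh. We set $M'_k(u)=F_k(\beta v,u)$.

\begin{lemma}\label{lem_gamma}
\textup{(a)} Given $k$, $\eps>0$ and a bounded set $\cB\subset\cE^1_z$, there is $m$ such that $M_{k,m}\ge M'_k-\eps$ on $\cB$.

\noindent\textup{(b)} Let $(u_j)$ be bounded in $\cE^1_z$, let $k_j\to\infty$, and assume $M'_{k_j}(u_j)\le c$. Then a subsequence converges to some $u\in\cE^1_z$ with $M(u)\le c$.
\end{lemma}
\begin{proof}
(a) For $u\in\cB$ we have $\int e^{\beta v}\nu\le C$, hence $\sup v\le C$. By (K1), the densities of the measures $\MA(v)$ are bounded in $L^2$. So the functions $v-\sup v$ lie in a compact subset of $C^0(X_z)$ \cite{kol}. Every continuous $\eta_k$-psh function is a uniform limit of elements of $\bigcup_m\FS_{k,m}$. By compactness, a single sufficiently divisible $m$ approximates all the $\beta(v-\sup v)$ within $\eps/2$. Finally, $F_k$ is unchanged when a constant is added to $w$, and $|F_k(w,u)-F_k(w',u)|\le2\sup|w-w'|$.

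\bsni (b) We have $H(v)=\int(\beta v-ku)\MA(v)$ and $\beta v-ku=\beta(v-u)-k_0u$. So \eqref{eq_F1} reads
$$M'_k(u)=H(v)+\beta I(u,v)+R(u)-k_0\int u\,(\MA(u)-\MA(v)).$$
Let $v_j$ correspond to $(k_j,u_j)$, and put $I_j=I(u_j,v_j)$. By \eqref{eq_holderI}, the last term is $O(I_j^\alpha(1+I_j)^{1-\alpha})$. As $H$ is bounded below, $I_j\to0$ and $H(v_j)\le c-R(u_j)+o(1)$. By (K1), a subsequence of $v_j-\sup v_j$ converges. Since $I_j\to0$, a subsequence of $u_j$ converges to a translate $u$ of the limit. Then $R(u_j)\to R(u)$ and $H(u)\le\liminf H(v_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sup}(iii) and (iv).]
Statement (iii) follows from Lemma \ref{lem_gamma}, applied to a constant sequence.

\bsni For (iv), normalize potentials by $E(u)=E(0)$. Then $\Gamma_z$ acts by isometries, and $d_\Gamma(u)=\inf_g\|g^*u\|$ is comparable to $J_\Gamma(u)$ up to constants. By (K3), for $T$ large we have $M\ge M(0)+3$ on the closed bounded set
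$$\cB=\{\|u\|=T,\ d_\Gamma(u)\ge T-1\}.$$
Lemma \ref{lem_gamma}(b) gives $k$ with $M'_k\ge M(0)+2$ on $\cB$. Lemma \ref{lem_gamma}(a) then gives $m$ with $M_{k,m}\ge M(0)+1\ge M_{k,m}(0)+1$ on $\cB$.

\bsni Let $u$ be smooth. The number $M(u)-M_{k,m}(u)$ is the infimum over $s$ of the entropy of $\MA(u)$ relative to the probability measure proportional to $|s|^{2/m}e^{-k(\phi_0+u)}$. This description is intrinsic, so $M_{k,m}$ is $\Gamma_z$-invariant on smooth potentials. We may thus assume $\|u\|\le d_\Gamma(u)+1$. By (i) we may also assume $\|u\|>T$.

\bsni The geodesic $(u_t)$ from $0$ to $u$ lies in $\cB$ at time $T/\|u\|$. By (ii), $M_{k,m}(u_t)$ is convex on $(0,1)$. It is upper semicontinuous at the endpoints by (i), because $u_t\le tu$. Therefore $M_{k,m}(u)\ge M_{k,m}(0)+\|u\|/T$.
\end{proof}

\section{The K-energy in the non-Archimedean limit.}\label{sec3}

\subsection{The main result.}

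\begin{theorem}\label{thm_slope}
Let $u\in\hat\cE^1(L)$ and $\varphi=u\na$. If $u$ is hybrid maximal, then $M(u_z)\le M\na(\varphi)\ell(z)+h(z)$ on $\bbd^*$, and $M(u_z)/\ell(z)\to M\na(\varphi)$ as $z\to0$. Otherwise, $\hat M(u)=+\infty$.
\end{theorem}

\noindent Subtracting a multiple of $\ell$ from $u$ does not affect the statement. So we assume $u\le0$, and $u$ extends to an $\omega$-psh function on $\pi^{-1}(\bbd)$. It has zero Lelong numbers on $X$, so the multiplier ideals $\cJ(pu)$ are cosupported in $\cX_0$.

\subsection{The upper bound.}

\begin{prop}\label{prop_upper}
For all $k$ and $m$, $\limsup_{z\to0}G_{k,m}(u_z)/\ell(z)\le M\na(\varphi)+c_kE\na(\varphi)$.
\end{prop}
\begin{proof}
Assume $M\na(\varphi)<\infty$. Fix an integer $d\ge1$, and set $\sigma=M\na(\varphi)+c_kE\na(\varphi)+1/d$. It suffices to show that $G_{k,m}(u_z)\le\sigma\ell(z)+C_d$ for small $z$.

\bsni\textit{First step: extension to a ramified cover.} Let $\cY$ be a resolution of the base change of $\cX$ by $z=t^d$. Take $0<|t_0|<1/4$, and let $D=\{|t-t_0|<1/2\}$, which contains $\{|t|<1/4\}$. Let $w=\frac1m\log|s|^2\in\FS_{k,m}$ on the fibre over $z_0=t_0^d$, with $\int e^{w-ku}\nu=1$.

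\bsni Extend $s$ to $\cX$, pull back, and multiply by a high power of $t/t_0$. As $\cJ(ku)$ contains a power of $z$, the result satisfies the hypothesis of Lemma \ref{lem_ext}. We obtain an extension $S$ with $\fint_D\|S\|_t\le2$. The function $W=\frac1m\log|S|^2$ is $\eta_k$-psh for $t\ne0$, and $W\le C\ell$ near $t=0$. Put
$$\psi(t)=\langle W_t;u_{t^d}\rangle_{\eta_k}.$$
We may assume $\psi(t_0)>-\infty$. Then $\psi$ is subharmonic on $D\setminus\{0\}$, with at most logarithmic growth at $0$. Since $u\le0$, we have $G_{k,m}(u_z)\le M(0_z)+c_kE(0_z)\le C$. Hence
\begin{equation}\label{eq_psi}
\psi(t)\le C+\log\|S\|_t,
\end{equation}
with $C$ independent of $t_0$ and $w$.

\bsni\textit{Second step: the slope of $\psi$.} For small $z$, set $\bar W_z=d^{-1}\sum_{t^d=z}W_t$. This is an $\eta_k$-psh function with $\bar W\le C\ell$. By convexity of the exponential, near $z=0$ we have
$$\int\Big(\int_{X_z}e^{\bar W-ku}\nu\Big)|z|^{2/d-2}\,i\,dz\wedge d\bar z<\infty.$$
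Let $Z=\{y_0=0\}$ be a component of an snc model, in coordinates $(y_0,y')$ at a general point. There, $\nu\wedge|z|^{-2}i\,dz\wedge d\bar z$ is comparable to $|y_0|^{2b_ZA(x_Z)-2}$ times Lebesgue measure. The mean of $\bar W-ku$ over $\{|y_0|=r\}\times\{|y'|<1\}$ is
$$\big(b_Z(k\varphi-\bar W\na)(x_Z)+o(1)\big)\log r^2.$$
By Jensen's inequality, integrability forces
$$\bar W\na\le k\varphi+A+1/d$$
at $x_Z$. The inequality extends by continuity to dual complexes, and then to $X_\K\an$ by means of the retractions. Integrating it against $\MA(\varphi)$ gives $\langle\bar W\na;\varphi\rangle\na_{\eta_k}\le\sigma$.

\bsni Now $d^{-1}\sum_{t^d=z}\psi(t)=\langle\bar W_z;u_z\rangle_{\eta_k}$. By \eqref{eq_limsup}, the circle means of $\psi$ are at most $(\sigma+o(1))\ell(t^d)$. Therefore $\psi(t)-\sigma\ell(t^d)$ extends subharmonically to $D$.

\bsni\textit{Third step: conclusion.} The submean inequality on $D$, together with \eqref{eq_psi}, gives
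$$\langle w;u_{z_0}\rangle_{\eta_k}-\sigma\ell(z_0)\le C+\log2+|\sigma|\fint_D\ell(t^d)\le C_d.$$
We conclude by taking the supremum over $w$.
\end{proof}

\subsection{The lower bounds.}

\begin{prop}\label{prop_lower}
Let $u$ be hybrid maximal, and let $v_z\in\cE^1_z$ satisfy $d_1(v_z,u_z)=o(\ell)$. Then $\liminf_{z\to0}M(v_z)/\ell(z)\ge M\na(\varphi)$.
\end{prop}
\begin{proof}
Choose $\omega$-psh smooth model functions $f_j$ with $f_j\na$ decreasing to $\varphi$. By (N2), (N3) and hybrid maximality,
$$\limsup_{z\to0}\ d_1(v_z,f_{j,z})/\ell\le E\na(f_j\na)-E\na(\varphi),$$
which tends to $0$ as $j\to\infty$. Let $f$ be a smooth model function with $f\na\le A$. It is a multiple of a difference of $\omega$-psh ones, up to a bounded function. So \eqref{eq_holder} allows us to replace $v_z$ by $f_{j,z}$, and (N3) gives
$$\frac1\ell\Big(\int f\MA(v_z)+R(v_z)\Big)\longrightarrow\int f\na\MA(\varphi)+R\na(\varphi).$$
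On an snc model on which $f$ is defined, the inequality $f\na\le A$ says that $e^f\nu\le Ce^{\kappa'}$, for a smooth metric $\kappa'$ on $K^{\log}_{\cX'}$. Hence $\int e^f\nu\le C\lambda^n$, as in \eqref{eq_nu}. Now apply \eqref{eq_entropy}. Since $A$ is lower semicontinuous, the supremum of $\int f\na\MA(\varphi)$ over all such $f$ is $\int A\MA(\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_slope}.]
Let $u$ be hybrid maximal, with $M\na(\varphi)<\infty$. By Corollary \ref{cor_max}, the function $M_{k,m}(u_z)-M\na(\varphi)\ell-h$ is subharmonic, with nonpositive upper limit on the unit circle. By Proposition \ref{prop_upper}, it is at most $o(\ell)$ at the origin. It is therefore nonpositive, and Theorem \ref{thm_sup}(iii) gives the upper bound for $M(u_z)$. Proposition \ref{prop_lower} then gives the limit. It also settles the case $M\na(\varphi)=\infty$.

\bsni Now assume that $\Delta=E\na(\varphi)-\hat E(u)>0$. There is $p_0$ such that, for every $p$, the sheaf $\cO((p+p_0)\cL)\otimes\cJ(pu)$ is generated over $\{|z|\le1/2\}$ by finitely many sections $s_i$ \cite[Lemma 3.4.1]{reb}. Then $f=(p+p_0)^{-1}\log\sum|s_i|^2$ is an $\omega$-psh smooth model function over that disc. By Demailly's approximation theorem \cite{dem}, $pu\le(p+p_0)f+O(1)$. As $u\le0$, we get $f\na\ge\varphi$.

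\bsni The function $\Theta(z)=\int_{X_z}e^{(p+p_0)f-pu}\nu$ is integrable near $0$ with respect to area. We have $\int(f-u)\MA(u)\ge E(f)-E(u)$, and both $\int u\MA(u)$ and $R(u)$ are at least $-C\lambda$. So \eqref{eq_entropy} gives
$$M(u_z)\ge\big((p+p_0)\Delta-C\big)\ell(z)-\log\Theta(z)-C_p,$$
with $C$ independent of $p$. Along some sequence $r\to0$ we have $\fint_{|z|=r}\Theta\le r^{-2}$. Hence $\hat M(u)\ge(p+p_0)\Delta-C-1$ for all $p$.
\end{proof}

\subsection{Convexity.}

By \cite[Theorem A]{rebgeo}, any two elements of $\cE^1(L_\K\an)$ are joined by a unique \emph{psh geodesic} $(\varphi_t)_{t\in[0,1]}$. It is characterized by two properties. First, $E\na(\varphi_t)$ is affine. Second, it is a decreasing limit of segments
$$\psi_t=p^{-1}\max_i\big(\log|s_i|+(1-t)a_i+ta_i'\big),$$
where the $s_i$ are sections of $pL_\K$ without common zeros and $a_i,a_i'\in\bbr$.

\begin{theorem}\label{thm_convex}
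Along a psh geodesic, $M\na(\varphi_t)\le(1-t)M\na(\varphi_0)+tM\na(\varphi_1)$.
\end{theorem}
\begin{proof}
Let $u^t$ be the hybrid maximal potential with limit $\varphi_t$. Let $t\mapsto v^t_z$ be the geodesic of $\cE^1_z$ from $u^0_z$ to $u^1_z$. We claim that $d_1(v^t_z,u^t_z)=o(\ell)$ for each $t$. Given the claim, Proposition \ref{prop_lower}, (K2) and Theorem \ref{thm_slope} yield the result.

\bsni Let $\psi_t\ge\varphi_t$ be a segment as above. Truncating Laurent series, we may take the $s_i$ convergent. Set
$$f^t=p^{-1}\log\sum_i|s_i|^2e^{((1-t)a_i+ta_i')\ell}.$$
Rounding the exponents to rationals in (N2) and (N3), we get $u^t\le f^t+o(\ell)$ and $E(f^t_z)=E\na(\psi_t)\ell+o(\ell)$. For fixed $z$, the path $t\mapsto f^t_z$ is a subgeodesic. Let $y^t_z$ be the geodesic with the same endpoints. By the comparison principle, both $u^t_z$ and $v^t_z$ are at most $y^t_z+o(\ell)$. Since $E$ is affine along geodesics,
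\begin{align*}
d_1(u^t_z,v^t_z)&\le2E(y^t_z)-E(u^t_z)-E(v^t_z)+o(\ell)\\
&=2\big((1-t)E\na(\psi_0)+tE\na(\psi_1)-E\na(\varphi_t)\big)\ell+o(\ell).
\end{align*}
The coefficient of $\ell$ tends to $0$ as $\psi$ decreases to $\varphi$.
\end{proof}

\begin{remark}
It is asserted in \cite[Theorem 1.3.1]{reb} that fibrewise geodesics between psh families form psh families. We avoid this statement, because it fails in general. On $\bbp^1\times\bbd$, the fibrewise midpoint of $\log(|x|^2+|y|^2)$ and $\log(|x+zy|^2+|y|^2)$ is given by the square root of the second Hermitian form. At $(x,y)=(1,0)$ it equals $\log(2/\sqrt{4+|z|^2})$, which is not subharmonic.
\end{remark}

\section{Uniform coercivity.}\label{sec4}

\subsection{Statement and a polynomial estimate.}

\begin{theorem}\label{thm_coercive}
Assume \eqref{star}, and let $r<1$. There are $\delta>0$ and a nonzero polynomial $q$ with the following property. If $0<|z|\le r$ and $q(z)\ne0$, then $M$ is $\Gamma_z$-invariant and
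$$M\ge\delta J_\Gamma+\log|q(z)|^2\quad\text{on }\cE^1_z.$$
In particular, $X_z$ has a cscK metric.
\end{theorem}

\noindent We first reduce to Fubini--Study potentials of a fixed level. We then spread the estimate of Theorem \ref{thm_sup}(iv) from infinitely many fibres to all but finitely many. Below, $q$ denotes a nonzero polynomial with $|q|\le1$ on $\overline\bbd$, which may change from line to line. Terms $-C\lambda$ can be absorbed into $\log|q|^2$.

\bsni For $p$ large, let $\sigma=(\sigma_1,\dots,\sigma_N)$ be a frame of $\pi_*(p\cL)$. It restricts to a basis on each $X_z$. For an $N\times N$ matrix $a$ such that $a\sigma$ has no zero on $X_z$, put
$$u_{z,a}=p^{-1}\log|a\sigma|^2\in\cE^1_z.$$

\begin{lemma}\label{lem_poly}
Let $\tau$ be a frame of the direct image of $p\cL$ or of $m(K^{\log}_\cX+k\cL)$, and let $c>0$. For matrices $b$ with $\|b\|=1$,
$$\int_{X_z}|b\tau|^c\,\nu\ge e^{-C\lambda}\qquad\text{and}\qquad e^{-C\lambda}\le\sup_{X_z}|b\tau|\le C.$$
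\end{lemma}
\begin{proof}
By compactness, only the lower bounds for small $z$ need proof. Take coordinates $(y_0,y')$ at a general point of a component of $\cX_0$, with $z$ a power of $y_0$. For $y_0\ne0$, the functions $\tau_i(y_0,\cdot)$ are linearly independent. So there are points $y'_j$ such that $\det(\tau_i(y_0,y'_j))$ vanishes only to finite order at $y_0=0$. By Cramer's rule, $\max_j|b\tau(y_0,y'_j)|\ge e^{-C\lambda}$. The submean inequality in $y'$ gives the integral bound.
\end{proof}

\subsection{Reduction to a fixed level.}

\begin{prop}\label{prop_reduction}
Given $k$, $m$ and $\eps>0$, there are $p$ and $C$ with the following property. Let $z\in\bbd^*$ and $u\in\cE^1_z$ with $M(u)<\infty$, and put $T=\max(M(u),0)+J(u)$. Then some $u'=u_{z,a}$ satisfies
$$M(u)\ge M_{k,m}(u')-\eps T-C\lambda,$$
$$J(u')\le J(u)+\eps T+C\lambda,\qquad J_\Gamma(u')\ge J_\Gamma(u)-\eps T-C\lambda.$$
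\end{prop}
\begin{proof}
In this proof, constants that depend on $p$ are written $C_p$. Normalize $\sup u=0$. Let $\omega_{\mathrm{FS}}$ be the Fubini--Study form of an embedding given by $\cL$. Fix $p_0$ with $p_0\omega-\theta\ge(n+1)\omega_{\mathrm{FS}}$. For $p>p_0$, let $(s_i)$ be a basis of $H^0(X_z,pL)$ which is orthonormal for $\int|s|^2e^{-(p-p_0)u}\nu$. Set $u'=p^{-1}\log\sum|s_i|^2$.

\bsni\textit{First step: $u'$ is close to $u$.} Given $x\in X_z$, choose $n$ linear forms cutting out on $X_z$ a reduced finite set which contains $x$, with Jacobian bounded below at $x$ for $\omega_{\mathrm{FS}}$. The Ohsawa--Takegoshi--Manivel theorem \cite[Chapter 13]{dem} extends from this set with a dimensional constant. It gives a section of norm one with
$$|s(x)|^2\ge C^{-1}e^{(p-p_0)u(x)}(\omega^n/\nu)(x).$$
By \eqref{eq_nu} and $u\le0$, it follows that $u'\ge u-C\lambda$. By Lemma \ref{lem_poly}, $u'\le C_p\lambda$.

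\bsni Since $\int e^{pu'-(p-p_0)u}\nu=N$, the inequality \eqref{eq_entropy} gives
$$p\int(u'-u)\MA(u)\le H(u)+\log N-p_0\int u\MA(u)\le CT+C_p.$$
Now $d_1(u,u'+C\lambda)=E(u'+C\lambda)-E(u)\le\int(u'+C\lambda-u)\MA(u)$. After replacing $u'$ by $u'-\sup u'$, we obtain
\begin{equation}\label{eq_close}
\sup u'=0,\qquad u'\ge u-C_p\lambda,\qquad d:=d_1(u,u')\le CT/p+C_p\lambda.
\end{equation}
Thus $J(u')\le J(u)+d$. For $g\in\Gamma_z$, we have $\sup g^*u'\ge\sup g^*u-C_p\lambda$ and $E(g^*u')-E(g^*u)=E(u')-E(u)\le d$. Hence $J_\Gamma(u')\ge J_\Gamma(u)-d-C_p\lambda$.

\bsni\textit{Second step: the K-energy.} Let $w\in\FS_{k,m}$ satisfy $\int e^{w-ku'}\nu=1$. Since $u'\le0$, Lemma \ref{lem_poly} gives $w\le C\lambda$. Put $w'=\max(w,ku')$, and take $k'\ge k$ with $\eta_k\le k'\omega$. Then $w'/k'$ is $\omega$-psh, and $u'\le w'/k'\le C\lambda$. Moreover $\int e^{w'-ku'}\nu\le1+\nu(X_z)$. By \eqref{eq_entropy} and \eqref{eq_holder},
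\begin{align*}
M(u)&\ge\int(w'-ku')\MA(u)+R(u)-C\lambda\\
&\ge F_k(w,u')-Cd^\alpha\big(J(u)+d+\lambda\big)^{1-\alpha}-C\lambda.
\end{align*}
By Young's inequality, the middle term is at most $\frac\eps2(J(u)+\lambda)+C_\eps d$, with $C_\eps$ independent of $p$. Take the supremum over $w$, and choose $p$ large in \eqref{eq_close}.
\end{proof}

\subsection{Spreading out.}

We now fix $p$ and assume \eqref{star}. Let $\mathrm{Ch}_z(\xi_0,\dots,\xi_n)$ be the Chow form of $X_z\subset\bbp^{N-1}$. We choose it holomorphic in $z$ and nonzero for every $z$, including $z=0$. Let $P(z,a)$ be the vector of coefficients of $\xi\mapsto\mathrm{Ch}_z(\xi_0a,\dots,\xi_na)$, scaled so that $|P|\le1$ when $\|a\|=1$ and $|z|\le1$. For $z\ne0$, it vanishes exactly when $a\sigma$ has a zero on $X_z$.

\bsni The Monge--Amp\`ere energy of $u_{z,a}$ is, up to normalization, the logarithm of the Chow norm \cite{zhang}, \cite{paul}. Together with Lemma \ref{lem_poly}, this gives
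\begin{equation}\label{eq_chow}
E(u_{z,a})=c_P\log|P|^2+O(\lambda),\qquad J(u_{z,a})=p^{-1}\log\|a\|^2-c_P\log|P|^2+O(\lambda),
\end{equation}
uniformly in $a$, where $c_P^{-1}=(n+1)p^{n+1}V$.

\begin{lemma}\label{lem_group}
There are a polynomial $q$, a constant $c_Q>0$ and a vector $Q(z,a)$ of homogeneous polynomials in $a$, with coefficients in $\cO(\overline\bbd)$, with the following property. If $q(z)\ne0$, then $M$ is $\Gamma_z$-invariant, and
$$J_\Gamma(u_{z,a})=c_Q\log|Q|^2-c_P\log|P|^2+O\big(1-\log|q(z)|\big).$$
\end{lemma}
\begin{proof}
Let $\tilde\Gamma_z\subset\mathrm{GL}_N$ be the identity component of the stabilizer of $\mathrm{Ch}_z$. It is isogenous to $\Gamma_z$. For $g\in\tilde\Gamma_z$ we have $g^*u_{z,a}=u_{z,ag}$ and $P(z,ag)=P(z,a)$. In view of \eqref{eq_chow}, we must estimate $\inf_g\|ag\|$.

\bsni Let $\cM$ be the field of functions meromorphic near $\overline\bbd$. For all but finitely many $z$, the group $\tilde\Gamma_z$ is the specialization of the corresponding group $\tilde\Gamma$ over $\cM$. By \eqref{star} and (K3), $\tilde\Gamma$ is reductive. Split reductive groups and their representations are defined over $\mathbb{Q}$. So $\tilde\Gamma=c\,\Gamma_0\,c^{-1}$ over $\overline\cM$, with $\Gamma_0\subset\mathrm{GL}_N(\bbc)$ reductive and $c\in\mathrm{GL}_N(\overline\cM)$. The entries of $c^{\pm1}$ are algebraic over $\cM$, so all their branches are bounded by $|q|^{-1}$.

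\bsni Let $Q_0$ be a basis of the $\Gamma_0$-invariant polynomials in $a$ of a sufficiently divisible degree $e$. By Kempf--Ness theory \cite{kn}, $\inf_{g\in\Gamma_0}\|ag\|^e$ is comparable to $|Q_0(a)|$. Let $Q$ be a basis of the $\tilde\Gamma$-invariants of degree $e$ over $\cM$, with denominators cleared. It spans the same space over $\overline\cM$ as $Q_0(ac)$. So $\inf_{g\in\tilde\Gamma_z}\|ag\|^e$ and $|Q(z,a)|$ agree up to a factor $|q(z)|^{\pm1}$. We take $c_Q=1/(pe)$.

\bsni Finally, the failure of invariance of $M$ is measured by the Futaki character. On a one-parameter subgroup of $\Gamma_0$, it is the Donaldson--Futaki invariant of a product configuration. This is constant in flat families, and it vanishes on the cscK fibres. So it vanishes whenever $q(z)\ne0$.
\end{proof}

\noindent Fix $k$, $m$ and $r<1$. On $\Omega=\{z\in\bbd^*,\ P\ne0\}$, set
$$\psi(z,a)=G_{k,m}(u_{z,a}),\qquad\Lambda(z,a)=\lambda(z)-\log|P(z,a)|^2.$$
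By Theorem \ref{thm_sup}(ii), $\psi$ is psh. The next lemma shows that it cannot have narrow dips.

\begin{lemma}\label{lem_tame}
There is $C$ with the following property. If $y=(z,a)\in\Omega$, with $|z|\le r$ and $\|a\|=1$, and if $|y'-y|\le e^{-C\Lambda(y)}$, then $y'\in\Omega$ and $\psi(y')\le\psi(y)+C$.
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(y)$. For $x\in X_z$, some matrix within distance $C|a\sigma(x)|$ of $a$ annihilates $\sigma(x)$, and $P$ vanishes at that matrix. Since $P$ is Lipschitz, $|P(z,a)|\le C|a\sigma(x)|$. Hence there is a ball $\cU$ of centre $y$ and radius $e^{-C\Lambda}$ such that, for all $y'=(z',a')\in\cU$,
$$|z'|\ge|z|/2,\qquad|P(y')|\ge|P(y)|/2,\qquad e^{-C\Lambda}\le|a'\sigma|\le C\ \text{ on }X_{z'}.$$

\bsni Let $w_0=\frac1m\log|b\tau|^2\in\FS_{k,m}$ with $\|b\|=1$. On $X_{z'}$ we have $\int e^{w_0-ku_{y'}}\nu\ge e^{-C\Lambda}$ by Lemma \ref{lem_poly}, and $\int e^{-ku_{y'}}\nu\le e^{C\Lambda}$. So for $C_1$ large, independently of $b$ and $y$, the function
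$$w=\tfrac1m\log\big(|b\tau|^2+e^{-C_1\Lambda}|\tau|^2\big)\ge w_0$$
satisfies $F_k(w,u_{y'})\ge F_k(w_0,u_{y'})-\log2$. It is defined on $\cX$, and belongs to $\FS_{k,m}$ on every fibre.

\bsni Over $\cU$, consider the functions $w$, $u_{y'}$ and $\log(\nu/\omega^n)$, and the $\omega$-horizontal lift of $\partial/\partial z$. They are bounded by $e^{C\Lambda}$, together with their derivatives up to order three. Differentiating under the integral sign, we see that
$$y'\longmapsto\langle w;u_{y'}\rangle_{\eta_k}-\gamma_{\eta_k}(z')-\log\int_{X_{z'}}e^{w-ku_{y'}}\nu$$
is $e^{C\Lambda}$-Lipschitz on $\cU$. After increasing the constant in the radius, it varies by at most $1$. As $\gamma_{\eta_k}$ is bounded, taking the supremum over $b$ proves the lemma.
\end{proof}

\begin{prop}\label{prop_spread}
Assume that $M_{k,m}\ge\delta J_\Gamma-C(z)$ on the smooth potentials of $X_z$, for infinitely many $z$ with $0<|z|\le r$. Then for every $\eps>0$ there is $q$ such that, for all $(z,a)\in\Omega$ with $|z|\le r$,
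$$M_{k,m}(u_{z,a})\ge\delta J_\Gamma(u_{z,a})-\eps J(u_{z,a})+\log|q(z)|^2.$$
\end{prop}
\begin{proof}
Normalize $\|a\|=1$, and regard all functions as defined on $\bbd\times\bbp^{N^2-1}$. By Theorem \ref{thm_sup}(i), $\psi$ is bounded above and log-homogeneous in $a$. So it extends to a quasi-psh function there. Put
$$\psi_0=(c_k-\delta)c_P\log|P|^2+\delta c_Q\log|Q|^2.$$
By \eqref{eq_chow} and Lemma \ref{lem_group}, the hypothesis says that $\psi\ge\psi_0-C(z)$ on infinitely many fibres. Since $\Lambda\le C(J+\lambda)$, it suffices to prove that $\psi\ge\psi_0-\eps\Lambda+\log|q|^2$ for every $\eps>0$.

\bsni For $j\ge1$, let $\psi_j=j^{-1}\log\sum|f_i|^2$, where the $f_i$ are local generators of $\cJ(j\psi)$. Over $\{|z|\le r\}$ this is well defined up to a bounded function. Demailly's approximation theorem gives $\psi\le\psi_j+C_j$. Conversely, on the ball of radius $\varrho=e^{-C\Lambda(y)}$ given by Lemma \ref{lem_tame}, the submean inequality yields
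$$|f_i(y)|^2\le C\varrho^{-2N^2}e^{j(\psi(y)+C)}\int|f_i|^2e^{-j\psi}.$$
This is the usual argument for tame weights \cite{bfj08}. Altogether,
\begin{equation}\label{eq_sandwich}
\psi_j-C\Lambda/j-C_j\le\psi\le\psi_j+C_j,
\end{equation}
with $C$ independent of $j$.

\bsni Take a log resolution of $\cJ(j\psi)$ and of the ideals generated by $P$ and $Q$, over a neighbourhood of $\{|z|\le r\}$. On it, $\psi_j-\psi_0$ is locally $\sum e_i\log|y_i|^2+O(1)$, for finitely many snc components $Z_i=\{y_i=0\}$. Suppose that $Z_i$ dominates the disc. For all but finitely many $z$, it then meets the fibre over $z$ transversally at a point lying on no other component. By \eqref{eq_sandwich}, $\psi_j-\psi_0$ is bounded below on infinitely many fibres, so $e_i\le0$.

\bsni The remaining components lie over finitely many points. Therefore $\psi_j-\psi_0\ge\log|q|^2$ for some $q$. We conclude by \eqref{eq_sandwich}, with $j\ge C/\eps$.
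\end{proof}

\subsection{Proof of Theorem \ref{thm_coercive}.}

\begin{proof}
Increasing $r$, we may assume that uncountably many fibres with $|z|\le r$ carry cscK metrics. By Theorem \ref{thm_sup}(iv), a single triple $(k,m,\delta)$, with $\delta$ rational, works for infinitely many of them. Fix $\eps>0$ with $(\delta+3)\eps\le\min(\delta/2,1)$, and let $p$ be given by Proposition \ref{prop_reduction}.

\bsni Let $q(z)\ne0$ and $M(u)<\infty$. By the invariance in Lemma \ref{lem_group}, we may assume $J(u)\le J_\Gamma(u)+1$. Propositions \ref{prop_reduction} and \ref{prop_spread} give
\begin{align*}
M(u)&\ge\delta J_\Gamma(u')-\eps J(u')-\eps T+\log|q|^2\\
&\ge\delta J(u)-(\delta+3)\eps T+\log|q|^2.
\end{align*}
Hence $M(u)+\max(M(u),0)\ge\frac\delta2J(u)+\log|q|^2$. Since $|q|\le1$, this implies $M(u)\ge\frac\delta4J_\Gamma(u)+\log|q|^2$. The last assertion follows from (K3).
\end{proof}

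\begin{corollary}\label{cor_zariski}
In a smooth polarized family over an irreducible smooth algebraic curve, the set of fibres that carry a cscK metric is either countable or cofinite. It is cofinite if one such fibre has finitely many polarized automorphisms.
\end{corollary}
\begin{proof}
Complete the curve, and cover it by finitely many coordinate discs, each relatively compact in a larger disc to which our setting applies. If the set is uncountable in one of the discs, it is cofinite there by Theorem \ref{thm_coercive}. It is then uncountable in every disc meeting that one, and we conclude by connectedness. The last claim follows from \cite{fs}.
\end{proof}

\section{Non-Archimedean minimizers.}\label{sec5}

\subsection{Existence and the minimal value.}

\begin{theorem}\label{thm_min}
Assume \eqref{star}. Then $M\na$ attains its minimum $\mu$ on $\cE^1(L_\K\an)$. Moreover,
$$\Mmin\le\mu\ell+h\quad\text{on }\bbd^*,\qquad\lim_{r\to0}\frac1{\ell(r)}\fint_{|z|=r}\Mmin=\mu.$$
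\end{theorem}
\noindent The statement about suprema in Theorem B follows from these two.

\begin{proof}
By Theorem \ref{thm_slope}, $\Mmin\le M\na(\varphi)\ell+h$ for every $\varphi\in\cE^1(L_\K\an)$. By Theorem \ref{thm_coercive}, for small $z$ the K-energy is $\Gamma_z$-invariant and
\begin{equation}\label{eq_coer}
M\ge\delta J_\Gamma-C\ell.
\end{equation}
In particular $-C\ell\le\Mmin\le C$ near $0$. Smooth K\"ahler potentials extend to nearby fibres, so $\Mmin$ is upper semicontinuous by (K2). Let
$$\mu_0=\liminf_{r\to0}\frac1{\ell(r)}\fint_{|z|=r}\Mmin,$$
and let $r_j\to0$ realize this lower limit. It suffices to find $\varphi$ with $M\na(\varphi)\le\mu_0$.

\bsni\textit{First step: boundary data.} For small $r$, we construct a smooth family $(v_\zeta)_{|\zeta|=r}$ of K\"ahler potentials with
\begin{equation}\label{eq_data}
E(v_\zeta)=0,\qquad v_\zeta\le C\ell(r),\qquad\fint_{|\zeta|=r}M(v_\zeta)\le\fint_{|\zeta|=r}\Mmin+2.
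\end{equation}
Choose a continuous function $f$ on the circle with $\Mmin<f\le C$ and $\fint f\le\fint\Mmin+1$. Each fibre has a smooth K\"ahler potential with $M<f$. By \eqref{eq_coer}, after moving it by $\Gamma_\zeta$ it also satisfies $J<C\ell$. It extends over an arc, on which both inequalities persist.

\bsni Cover the circle by finitely many such arcs, and patch the potentials by convex combinations over short transition arcs. The bound on $J$ survives, because $J$ is convex. The K-energy of the convex combinations is bounded independently of the lengths of the transition arcs. So these arcs add at most $1$ to the mean of $M$ if they are short enough. Normalizing $E=0$ gives \eqref{eq_data}. By \eqref{eq_coer}, we also have $\fint|M(v_\zeta)|\le C\ell(r)$.

\bsni\textit{Second step: the Dirichlet problem.} By \cite[Theorem 1.4.4, Proposition 1.4.7]{reb}, there is a continuous $\omega$-psh function $u^r$ over $\{r\le|z|\le1\}$, with boundary values $v$ and $0$, such that $E(u^r_z)$ is harmonic. Thus $E(u^r_z)=0$. The maximum principle gives $u^r\le\chi+C\ell\le C'\ell$, uniformly in $r$.

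\bsni Let $h_r$ be the harmonic function on the annulus with boundary values $M(v_\zeta)$ and $M(0_\zeta)$. By Corollary \ref{cor_max} and Theorem \ref{thm_sup}(iii), $M(u^r_z)\le h_r(z)$. Expanding in Fourier series, for $|z|\ge2r$ we find
$$h_r(z)=h(z)+\frac{\ell(z)}{\ell(r)}\fint_{|\zeta|=r}\big(M(v_\zeta)-h(\zeta)\big)+O\Big(\frac{r\ell(r)}{|z|}\Big).$$
Therefore $\limsup_jM(u^{r_j}_z)\le\mu_0\ell(z)+h(z)$ for every $z\in\bbd^*$.

\bsni\textit{Third step: the limit.} The functions $u^{r_j}$ are locally uniformly bounded above. They do not tend to $-\infty$, since $E(u^{r_j}_z)=0$. So a subsequence converges in $L^1_{\mathrm{loc}}(X)$ to an $\omega$-psh function $u\le C'\ell$. After extracting again, it converges in $L^1(X_z)$ for almost every $z$.

\bsni On such a fibre, the sequence is $d_1$-bounded and has bounded entropy. By (K1), it converges for $d_1$. Hence, for almost every $z$,
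$$E(u_z)=0,\qquad M(u_z)\le\mu_0\ell(z)+h(z).$$
The function $E(u_z)$ is subharmonic by Lemma \ref{lem_deligne}, so it vanishes everywhere. Thus $u\in\hat\cE^1(L)$ and $\hat M(u)\le\mu_0$. By Theorem \ref{thm_slope}, $u$ is hybrid maximal and $M\na(u\na)=\hat M(u)\le\mu_0$.
\end{proof}

\end{document}
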